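# Categorified Nakajima operators and the derived category of the commuting stack

Claude

*Autonomous unpublished manuscript*

**Abstract.** We describe the pieces of the categorical Hall algebra of the plane. For coprime length and weight, the quasi-BPS category is generated by one exceptional object once the centre of mass is removed. This proves a conjecture of Pădurariu and Toda. Hall powers of these objects generate all the other quasi-BPS categories, and each category depends only on the greatest common divisor of length and weight. Acting on Hilbert schemes and on instanton moduli spaces of any rank, the exceptional objects categorify the Nakajima operators of every length, together with the Heisenberg relation between each operator and its adjoint.

## 1. Introduction

Cautis and Licata [CL] lifted the Heisenberg action on the cohomology of Hilbert schemes to derived categories. Their functors are Schur summands of powers of the functor that adds one point. In [CL, §8.2] they ask for a categorification of Nakajima's own operators, which add $d$ points at a single place. Functors that add points come from the derived category of the stack $\mathcal C(d)$ of length $d$ sheaves. We work over $\mathbb C$ on the plane, where $\mathcal C(d)$ is the derived commuting stack of $\mathfrak{gl}_d$.

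By [P], $D^b(\mathcal C(d))$ has a semiorthogonal decomposition into Hall products of *quasi-BPS categories* $\mathbb T(d)_w$. Their $\mathbb Z/2$-graded versions $\mathbb S(d)_w$ are the pieces of the Donaldson–Thomas categories of $\mathrm{Hilb}(\mathbb C^3)$ [PT1]. For $v=(d,w)$, let $\mathcal T_v$ be the torus-equivariant quasi-BPS category with the centre of mass removed (§2). Write $*$ for the Hall product and $\mathfrak h_n$ for the reflection representation of $S_n$.

**Theorem A.** *If $v=(d,w)$ is primitive, then $\mathcal T_v$ is generated by one exceptional object $E_v$. If $\det(b,a)=1$, there is an exact triangle*
$$E_b*E_a\to E_a*E_b\to E_{a+b}.\tag{1}$$
*The reduced category $\mathbb T(d)^{\rm red}_w$ is equivalent to $D^b(\mathbb C^2)$.*

**Theorem B.** *Let $v$ be primitive and $n\ge1$.*

1. *$\mathcal T_{nv}$ is generated by $E_v^{*n}$, whose Ext algebra is $\mathbb C[\mathfrak h_n\otimes\mathbb C^3]\rtimes S_n$. The symmetric group actions are compatible with Hall products.*
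2. *There is a dg equivalence $\mathcal T_{nv}\simeq\mathcal T_{(n,0)}$. The categories $\mathbb T(d)_w$ and $\mathbb S(d)_w$ depend only on $\gcd(d,w)$.*

So every rational slope carries Schur objects $E_v^\lambda$ that multiply by the Littlewood–Richardson rule, as the functors $P_i^\lambda$ of [CL] do.

Let $M_m$ be the moduli space of framed rank $r$ torsion-free sheaves on $\mathbb P^2$ with $c_2=m$. For $r=1$ it is $\mathrm{Hilb}^m(\mathbb C^2)$. For primitive $v=(d,w)$, the Hall action of $E_v$ is a functor
$$\mathsf P:D^b(M_m\times\mathbb C^2)\to D^b(M_{m+d})$$
that modifies a sheaf by length $d$ at one point.

**Theorem C.** *The functor $\mathsf P$ has a right adjoint $\mathsf Q$, and on $D^b(M_m\times\mathbb C^2)$ there is an exact triangle of dg functors*
$$\bigoplus_{k=0}^{rd-1}\mathrm{id}[-2k]\to\mathsf{QP}\to\mathsf{PQ}.$$

In $\mathsf{PQ}$, the functor $\mathsf Q$ creates a new factor $\mathbb C^2$ and $\mathsf P$ uses the old one. The triangle categorifies $[a(d),a(-d)]=rd$.

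**Previous results.** Pădurariu and Toda computed the localized K-theory of the quasi-BPS categories [PT1]. In the coprime case they proved a support theorem and computed the integral K-theory modulo torsion [PT2]. The generation statement and the equivalence in Theorem A are conjectured in [PT2, §1.5] and [PT3], and the latter announces the case $d=2$. Zhou and Zhu [ZZ] proved an integral slope factorization in K-theory. Candidate generators appear in [GN, PT1]. For the commuting stack of $GL_n\times\mathfrak{gl}_n$, Bezrukavnikov, Losev and Ma [BLM] realize categorical generators through Hodge modules and study symmetric group actions. We do not use their results.

Krug extended the Heisenberg functors of [CL] to all symmetric quotient stacks [K1]. In rank one he constructed $\mathbb P$-functor analogues of the Nakajima operators in the range $d>m$ [K2]. Neguţ proved the Heisenberg relations in K-theory in arbitrary rank [N], and Zhao categorified the commutators of length one operators [Z]. To my knowledge Theorems A–C are new beyond these cases.

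**Scope.** We do not claim that the dg algebra in Theorem B is formal. The stronger expectation $\mathbb S(nd)_{nw}\simeq\mathrm{MF}(\mathbb C^{3n}/S_n,0)$, see [PT1, §1.7], is therefore established only at the level of Ext algebras, and otherwise reduced to slope zero. We do not claim that the triangle in Theorem C splits.

**Method.** The key step is a purity argument. In a suitable $\mathbb Z^3$-grading, certain Ext algebras lie in the positive octant, and Calabi–Yau duality then forces them into degree zero. The induction on lattice triangles follows the pattern of [BS]. The triangle (1) resembles the cuspidal exact sequences of [BKM], and §4 is modelled on the five-term relation of [GM].

## 2. Factorizations and parabolic functors

### Gradings

Let $\Gamma=\mathbb Z^3$ have basis $\theta_1,\theta_2,\theta_3$, and put $\delta=\theta_1+\theta_2+\theta_3$. The parity of a degree is the sum of its coordinates mod 2. Give the entries of a matrix $X_i$ degree $\delta-\theta_i$, so that $W=\operatorname{tr}X_3[X_1,X_2]$ has degree $2\delta$. A *factorization* is an equivariant $\Gamma$-graded module with an operator of degree $\delta$ whose square is $W$. We use derived functors of factorizations as in [BFK].

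A *class* is a pair $v=(d,w)\in\mathbb Z_{>0}\times\mathbb Z$, of length $|v|=d$. Put $\det((d,w),(e,u))=du-ew$. Let $\mathcal M_v$ be the category of coherent factorizations on $\mathfrak{sl}_d^3/GL_d$ on which scalars act with weight $w$. The symbols $\operatorname{Hom}$ and $\operatorname{End}$ denote cohomology in all degrees, and thick subcategories are closed under all degree shifts.

Every object has a minimal model $F_0\otimes\mathcal O$, whose differential vanishes at the origin. In particular $\mathcal M_v$ is idempotent complete. The *weights* of $F$ are those of the representation $F_0$.

Put $\mathbb K=\mathbb Z[\Gamma]/(t^\delta+1)$ and $q_i=t^{\delta-\theta_i}$, so that $q_1q_2q_3=1$. Put $\varpi=\prod_i(1-q_i)$. Factorizations are supported on commuting triples, so $\operatorname{Hom}(F,F')$ is finite over the ring generated by the $\operatorname{tr}X_i^k$. Its Hilbert series therefore specializes to a biadditive Euler form $\chi(F,F')\in\operatorname{Frac}\mathbb K$.

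### Induction and restriction

A decomposition $V=V_1\oplus\dots\oplus V_k$ defines a parabolic subgroup $P=LU$ of $G=GL(V)$, with $\mathfrak u=\bigoplus_{i<j}\operatorname{Hom}(V_i,V_j)$. Let $\mathfrak g,\mathfrak p,\mathfrak l$ be the traceless parts of the Lie algebras. The maps $\mathfrak l^3/L\xleftarrow{q}\mathfrak p^3/P\xrightarrow{p}\mathfrak g^3/G$ define
$$\operatorname{Ind}A=p_*(q^*A\otimes\det\mathfrak u^{-1}),\qquad \operatorname{Res}F=R\Gamma(U,F|_{\mathfrak p^3})\otimes\det\mathfrak u^{-1}.$$
The dualizing complex of $p$ is $\det\mathfrak u^{-2}$ in degree zero: each root contributes $\theta_1+\theta_2+\theta_3$ from the normal directions and $-\delta$ from $G/P$. Hence $\operatorname{Res}$ is right adjoint to $\operatorname{Ind}$. Both are transitive.

For two blocks, $\mathfrak l^3=\mathfrak{sl}(V_1)^3\times\mathfrak{sl}(V_2)^3\times\mathbb C^3$. The last factor has coordinates $c=(c_1,c_2,c_3)$, the relative centre of mass. We write $A\boxtimes B$ for the external product of $A$, $B$ and $\mathbb C[c]$, and put $A*B=\operatorname{Ind}(A\boxtimes B)$.

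Let $\operatorname{Res}_aF$ be the summand of $\operatorname{Res}F$ whose first block has class $a$. A *vertex* of $F$ is a class $a$ with $0<|a|<d$ and $\operatorname{Res}_aF\neq0$.

### Windows

Write $v=(d,w)=nv_0$ with $v_0$ primitive. The *height* of $a$ above the chord from $0$ to $v$ is $h(a)=\det(v_0,a)$. Let $\lambda_e$ scale the first $e$ basis vectors. The category $\mathcal T_v\subset\mathcal M_v$ consists of the objects whose weights $\nu$ satisfy
$$|\langle\lambda_e,\nu\rangle-ew/d|\le e(d-e)\qquad(0<e<d).$$
An object is *cuspidal* if all these inequalities are strict. For primitive $v$, every object of $\mathcal T_v$ is cuspidal.

Replacing $\mathfrak{sl}_d$ by $\mathfrak{gl}_d$ gives, by Koszul duality, the torus-equivariant $\mathbb T(d)_w$. The Hall products agree up to the order of the factors and a degree shift depending on the product of their lengths; see [PT1] and [ZZ, §2.2]. Pullback from $\mathfrak{sl}_d^3$ to $\mathfrak{gl}_d^3$ is split injective on $K_0$. So [PT1, Theorem 1.2] and [PT2, §1.6] give the following fact.

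**(K)** *The $\mathbb K$-rank of $K_0(\mathcal T_{nv_0})$ is at most the number of partitions of $n$. The Hall product on $\bigoplus_nK_0(\mathcal T_{nv_0})\otimes\operatorname{Frac}\mathbb K$ is commutative.*

**Lemma 1.** *An object lies in $\mathcal T_v$ exactly when all its vertices have height $\ge0$. It is cuspidal exactly when they all have height $>0$. For $F\in\mathcal T_v$ and $A\in\mathcal M_a$,*
$$\operatorname{Hom}(A*B,F)=0\text{ if }h(a)<0,\qquad \operatorname{Hom}(F,A*B)=0\text{ if }h(a)>0.$$

*Proof.* Compute $\operatorname{Res}$ by the Chevalley–Eilenberg complex. The space $\mathfrak u^*$ has $\lambda_e$-weight 1. Suppose the least $\lambda_e$-weight of $F$ is $u-e(d-e)$. Then $\operatorname{Res}_{(e,u')}F=0$ for $u'<u$, while $\operatorname{Res}_{(e,u)}F$ is a nonzero minimal factorization. The lower weight bounds imply the upper ones by Weyl symmetry. This proves everything except the last vanishing. For that, use $\operatorname{Hom}(F,\operatorname{Ind}C)=R\Gamma(\mathfrak l^3/L,\operatorname{Res}(F^\vee)\otimes C)$, where all $\lambda_e$-weights are positive. ∎

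The proof also shows that a nonzero object of length greater than one has a vertex.

### The Mackey filtration

Let $P,Q$ be parabolic subgroups. A $Q$-orbit on $G/P$ corresponds to a decomposition $V=\bigoplus V_{ij}$, with $V_{ij}$ in block $i$ of $Q$ and block $j$ of $P$. Put $K=\prod GL(V_{ij})$ and
$$\mathfrak m=\mathfrak u_Q\cap\mathfrak u_P=\bigoplus_{i<i',\,j<j'}\operatorname{Hom}(V_{ij},V_{i'j'}).$$

**Lemma 2.** *Each central weight component of $\operatorname{Res}_Q\operatorname{Ind}_PA$ has a finite filtration, natural in $A$, whose pieces are the corresponding components of*
$$\operatorname{Ind}_K^{L_Q}\big(\operatorname{Res}^{L_P}_KA\otimes N\big).$$
*The orbits occur in an order with smaller orbits first. For each orbit, $N$ runs over the graded irreducible $K$-summands of the supersymmetric algebra $\operatorname{Sym}(\mathfrak m^*\otimes\Lambda[\theta_1,\theta_2,\theta_3])$.*

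*Proof.* By base change, we take cohomology over $G/P$ of the derived restriction to $G/P\times\mathfrak q^3$ of the factorization on $G\times_P\mathfrak p^3$. We then take $U_Q$-cohomology. Filter by local cohomology along the $Q$-orbits. Fix an orbit $Q/(Q\cap P)$ and put $s=\dim\mathfrak m$. We filter its contribution three more times.

First, the normal space to the orbit is $\mathfrak g/(\mathfrak p+\mathfrak q)=\mathfrak m^*$. Filtering by pole order gives the restriction to the orbit, tensored with $\operatorname{Sym}\mathfrak m^*\otimes\det\mathfrak m^{-1}$, placed in degree $s\delta$.

Second, the fibre at the base point involves $\mathcal O_{\mathfrak q^3}\otimes^L\mathcal O_{\mathfrak p^3}$. Filter it by its Tor sheaves, taking $A$ locally free. They form an exterior algebra over $\mathcal O_{(\mathfrak p\cap\mathfrak q)^3}$ on three copies of $\mathfrak m$, of degrees $-\theta_i$. This is $\Lambda(\bigoplus_i\mathfrak m^*\theta_i)\otimes\det\mathfrak m^3$, shifted by $-s\delta$.

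The two shifts cancel. The spaces $\mathfrak u_Q\cap\bar{\mathfrak u}_P$ and $\mathfrak u_P\cap\bar{\mathfrak u}_Q$ are dual, where a bar denotes the opposite nilradical. So the total determinant twist is
$$\det\mathfrak u_Q^{-1}\det\mathfrak u_P^{-1}\det\mathfrak m^2=\det(\mathfrak u_Q\cap\mathfrak l_P)^{-1}\det(\mathfrak u_P\cap\mathfrak l_Q)^{-1}.$$
These are exactly the twists in $\operatorname{Res}_K^{L_P}$ and $\operatorname{Ind}_K^{L_Q}$.

Third, push forward to $(\mathfrak p\cap\mathfrak l_Q)^3/(P\cap L_Q)$, using the Chevalley–Eilenberg complex of $\mathfrak u_Q\cap\mathfrak p=\mathfrak m\oplus(\mathfrak u_Q\cap\mathfrak l_P)$. Choose a central cocharacter of $K$ that is positive on the dual of the nilradical of $\mathfrak p\cap\mathfrak q$. Filter by the total weight of the variables coming from $\mathfrak m^*$, and then by the number of cochain variables among them. On the associated graded, these variables split off as the factor
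$$\operatorname{Sym}\Big(\bigoplus_{i<j}\mathfrak m^*\theta_i\theta_j\Big)\otimes\Lambda(\mathfrak m^*\theta_1\theta_2\theta_3).$$
The other factor computes $\operatorname{Res}^{L_P}_KA$, and the remaining pushforward is $\operatorname{Ind}_K^{L_Q}$.

Finally, $\mathfrak u_Q^*\supset\mathfrak m^*$ has positive weight for a central cocharacter of $L_Q$. So only finitely many $N$ contribute to each component. ∎

In particular, let $A_j\in\mathcal M_{a_j}$. A nonzero piece of $\operatorname{Res}_p(A_1*\dots*A_k)$ requires
$$p=p_1+\dots+p_k+(0,m),\qquad m\ge0,\tag{2}$$
where each $p_j$ is $0$, $a_j$, or a vertex of $A_j$. Here $m=0$ exactly when $N$ is the constant summand.

### Three further tools

A family of objects *detects* a category if every nonzero object receives a nonzero morphism from a member of the family.

**Lemma 3.** *(a) If $\mathcal A$ detects $\mathcal M_a$ and $\mathcal B$ detects $\mathcal M_b$, then the objects $A\boxtimes B$ detect the coherent factorizations of class $(a,b)$ on $\mathfrak l^3/L$.*

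*(b) If $\operatorname{End}(C)$ has finite global dimension, then every $F$ sits in a triangle $F'\to F\to F''$ with $\operatorname{Hom}(C,F'')=0$, where $F'$ is an iterated cone of shifted summands of $C$.*

*Proof.* (a) Let $C\ne0$. Its restriction to $\mathfrak{sl}(V_1)^3$ is nonzero by minimality, so some $A\in\mathcal A$ detects this restriction. Let $C_A$ be the complex of $GL(V_1)$-invariant maps from $A$ to $C$. It is a factorization on $\mathfrak{sl}(V_2)^3$, finite over $S_1[c]\otimes\mathcal O(\mathfrak{sl}(V_2)^3)$, where $S_1$ is the invariant ring of the first block. Tensor it with the Koszul complex on homogeneous generators of the maximal ideal of $S_1[c]$. The result lies in $\mathcal M_b$ and is nonzero by graded Nakayama. Some $B\in\mathcal B$ detects it, and then $\operatorname{Hom}(A\boxtimes B,C)\neq0$.

(b) The module $\operatorname{Hom}(C,F)$ is finite over the noetherian ring $\operatorname{End}(C)$. Realize its projective cover by a morphism to $F$, take the cone, and use induction on projective dimension. ∎

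The support statement in the next lemma is due to [PT2] when $v$ is primitive.

**Lemma 4.** *Let $F$ be cuspidal. Then $F$ is supported on the nullcone, so $\operatorname{Hom}(F,F')$ is finite-dimensional for every $F'\in\mathcal M_v$. If $F'\in\mathcal T_v$, then $\operatorname{Hom}(F',F)\cong\operatorname{Hom}(F,F')^*$, with no degree shift.*

*Proof.* We may assume $d>1$. If the support is not in the nullcone, it contains a nonzero semisimple commuting triple $\xi$. Say $X_1\ne0$. Split $V$ into an eigenspace of $X_1$, of dimension $e$, and the sum of the others.

Differentiating $\partial^2=W$ twice shows that $H(F|_\xi)\ne0$ is a module over the Clifford algebra of the Hessian. In the variables $X_2,X_3$, the Hessian pairs $\mathfrak u^2$ perfectly with $\bar{\mathfrak u}^2$. So the product of a basis of $\mathfrak u^2$ acts nontrivially. This product changes the $\lambda_e$-weight by $2e(d-e)$. But the weights of $F$ lie in an open interval of that length, a contradiction.

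For duality, put $S=\mathcal O(\mathfrak g^3)^G$ and $g=\dim\mathfrak g$. The group $PGL_d$ acts freely with closed orbits outside codimension two. We use three standard facts; see [ŠV, §§4.1, 4.4].

- The ring $S$ is Gorenstein of dimension $2g$, and its canonical module is $(\omega_{\mathfrak g^3})^G$ (Knop). This module is generated in degree $2g\delta$.
- The $S$-dual of a module of covariants is the module of covariants of the dual representation.
- The module of covariants of highest weight $\nu$ is Cohen–Macaulay if $\nu+2\rho$ lies in the interior of the zonotope spanned by the weights of $\mathfrak g^3$ (Van den Bergh).

The zonotope is $3\Pi$, where $\Pi=\operatorname{conv}(S_d\cdot2\rho)$ is the centred window polytope. The weights of $F^\vee\otimes F'$ lie in the interior of $2\Pi$. So $H=(F^\vee\otimes F')^G$ is a maximal Cohen–Macaulay module with a differential, and its $S$-dual computes $\operatorname{Hom}(F',F)$.

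We may therefore compute that dual with the minimal graded injective resolution of $S$. The cohomology of $H$ has finite length, so only the last term contributes. It gives the graded dual of the cohomology, shifted by $2g\delta-2g\delta=0$. ∎

Let $E_{(1,w)}=\mathbb C$, in degree zero. A *monomial* is a Hall product of such objects. Call $F$ *positive* if $\operatorname{Hom}(I,F)$ has degrees in $\mathbb N^3$ for every monomial $I$. Call $F$ *negative* if it is built from monomials by extensions, summands and the shift $[1]$.

Negative objects are closed under Hall products and under cones of degree zero maps. Morphisms from a negative object to a positive one have degrees in $\mathbb N^3$.

**Lemma 5.** *If $A$ and $B$ are positive, so is $A*B$. Moreover, every power of $c_i$ acts injectively on the part of $\operatorname{Hom}(I,A*B)$ whose degree has $i$-th coordinate zero.*

*Proof.* Apply Lemma 2 with $Q$ a Borel subgroup. Every $N$ has degrees in $\mathbb N^3$, and so do $\mathbb C[c]$ and $\mathbb C[c]/(c_i)$. Hence both $A*B$ and $C=\operatorname{Ind}((A\boxtimes B)/c_i)$ are positive.

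The kernel of $c_i$ in degree $\gamma$ is a quotient of $\operatorname{Hom}^{\gamma-\theta_i}(I,C)$, which vanishes when $\gamma_i=0$. Multiplication by $c_i$ preserves the $i$-th coordinate of the degree, so the same holds for its powers. ∎

## 3. Generation and Ext algebras

We prove the first two assertions of Theorem A together with Theorem B(1), by induction on length. We also prove that each $E_v$ is both positive and negative. Length one is clear. Fix $v=(d,w)=nv_0$ with $d>1$.

A primitive class $a$ with $|a|>1$ has unique *parents*: classes $a^\pm$ with $a=a^++a^-$ and $\det(a^-,a^+)=1$.

Call $A'*A''\in\mathcal M_a$ a *low product* if the class of $A'$ is strictly below the chord of $a$. Let $a=ka_0$ with $a_0$ primitive and $|a|<d$. By induction and Lemmas 1 and 3(a), the low products together with $E_{a_0}^{*k}$ detect $\mathcal M_a$.

### Step 1. Detecting cuspidal objects

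*Claim. If $F\in\mathcal T_v$ is nonzero and cuspidal, then $\operatorname{Hom}(E_a*E_b,F)\ne0$ for some primitive $a,b$ with $a+b=v$ and $h(a)=1$.*

Choose a vertex $a$ of $F$ of least height $\eta>0$, and of least length among those. Put $b=v-a$. By Lemma 3(a), $\operatorname{Hom}(A*B,F)\ne0$ for members $A,B$ of the detecting families above. If $A$ or $B$ were a product with first factor on or below its chord, associativity would give a vertex of $F$ of height less than $\eta$. So $a$ and $b$ are primitive, $A=E_a$ and $B=E_b$. It remains to show $\eta=1$.

Suppose $|a|>1$. By (1), one parent of $a$ is a vertex of $F$. Its height exceeds $\eta$, so the other parent has negative height. That parent is $a^-$, since $a^+$ is steeper than $a$. Hence
$$v_0=ka+\eta a^-,\qquad k=-h(a^-)\ge1.$$
Suppose $|b|>1$. Then $a+b^+$ or $a+b^-$ is a vertex, so one parent of $b$ has height $\ge0$. It must be $b^+$. Hence
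$$v_0=lb+\eta b^+,\qquad l=h(b^+)\ge0.$$

Assume $\eta\ge2$ and $d\ge3$. In the second formula $l\ge1$, because $v_0$ is primitive. At least one formula applies. Since $|v_0|\le|a|+|b|$, it forces the other class to have length at least $\eta$, so both apply. They give $2|v_0|>d$, so $v=v_0$. Then
$$b=(k-1)a+\eta a^-,\qquad a=(l-1)b+\eta b^+.$$
Primitivity forces $k,l\ge2$. This gives $|b|>|a|>|b|$, which is absurd.

If $d=2$, write $a=(1,u)$. The least $\lambda_1$-weight of $F$ is $u-1$, and it is at most $w/2$. So $w/2<u\le w/2+1$, which means $\eta=1$.

### Step 2. The commutator

Fix primitive $a,b$ with $a+b=v$ and $h(a)=1$. Put $U=E_a*E_b$ and $D=E_b*E_a$. For either product, write (2) as $p=p_a+p_b+(0,m)$. Lemma 1 gives $h(p_a)\ge|p_a|/|a|$ and $h(p_b)\ge-|p_b|/|b|$. Heights are integers, so
$$h(p_a)\ge1\text{ unless }p_a=0,\qquad h(p_b)\ge0\text{ unless }p_b=b.\tag{3}$$
Thus $b$ is the only vertex of negative height, and $\operatorname{Res}_bU\cong\operatorname{Res}_bD\cong E_b\boxtimes E_a$.

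The counit is therefore a degree zero map $D\to U$. After $\operatorname{Res}_b$ it is a split surjection between isomorphic objects, hence an isomorphism. By Lemma 1 its cone $\Theta$ lies in $\mathcal T_v$, and
$$\operatorname{Hom}(\Theta,F)=\operatorname{Hom}(U,F)\quad\text{for }F\in\mathcal T_v.\tag{4}$$

### Step 3. Purity

*Claim. A cuspidal summand $\Theta'$ of $\Theta$ is positive and negative, and $\operatorname{End}(\Theta')$ is concentrated in degree zero.*

It is negative because $D$ and $U$ are. Let $I$ be a monomial, and let $\xi:I\to\Theta'$ have degree $\gamma$ with $\gamma_i<0$. Let $\partial:\Theta'\to D$ be the connecting map, of degree $\delta$.

The space $\operatorname{Hom}(\Theta',D)$ is finite-dimensional, so a power of $c_i$ kills $\partial$, and hence kills $\partial\xi$. The degree of $\partial\xi$ has $i$-th coordinate at most zero. By Lemma 5, $\partial\xi=0$. So $\xi$ lifts to $U$. Since $U$ is positive, $\xi=0$.

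Hence $\Theta'$ is positive, and $\operatorname{End}(\Theta')$ has degrees in $\mathbb N^3$. By Lemma 4 its degrees also lie in $-\mathbb N^3$.

### Step 4. Primitive classes

Let $n=1$. Then $(a,b)=(v^+,v^-)$ is the only pair allowed in Step 1, so $\Theta$ detects $\mathcal T_v$ by (4). By Step 3,
$$\dim\operatorname{End}(\Theta)=\chi(U,U)-\chi(U,D).$$
We show that this number is 1.

First, let $x$ be primitive with $1<|x|<d$. Then
$$[\operatorname{Res}_{x^+}E_x]=\varpi\,[E_{x^+}\boxtimes E_{x^-}].\tag{5}$$
Indeed, neither object receives a nonzero map from $A\boxtimes B$ when $A$ or $B$ is a low product. For the left side this holds because $x^+$ has height one above the chord of $x$ and $E_x$ is cuspidal. By Lemma 3, the left object is an iterated cone of shifts of $E_{x^+}\boxtimes E_{x^-}$. The latter has endomorphism ring $\mathbb C[c]$, while $\operatorname{Hom}(E_{x^+}*E_{x^-},E_x)=\mathbb C$. This determines the coefficient in (5).

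Lemma 1 and (1) also give
$$\chi(E_x,E_{x^+}*E_{x^-})=0,\qquad\chi(E_x,E_{x^-}*E_{x^+})=-1.\tag{6}$$

Now apply Lemma 2 to $\operatorname{Res}_aU$ and $\operatorname{Res}_aD$. No class of length between $0$ and $d$ has height zero. By (3), the equation $a=p_a+p_b+(0,m)$ has the solution $(p_a,p_b,m)=(a,0,0)$ and one other. The first solution contributes $1/\varpi$ to both Euler characteristics. The other is as follows.

- If $|a|<|b|$, it is $(0,a,0)$, and $a=b^+$. By (5), its piece has class $\varpi[E_a\boxtimes(E_{b^+}*E_{b^-})]$ for $U$, and $\varpi[E_a\boxtimes(E_{b^-}*E_{b^+})]$ for $D$. By (6) the contributions are $0$ and $-1$.
- If $|a|>|b|$, it is $(a^+,b,0)$, and $b=a^-$. The classes are $\varpi[(E_{a^+}*E_{a^-})\boxtimes E_b]$ and $\varpi[(E_{a^-}*E_{a^+})\boxtimes E_b]$. Again the contributions are $0$ and $-1$.
- If $|a|=|b|=1$, it is $(0,b,1)$. For $U$ there is no piece, since $\mathfrak m=0$. For $D$ the contribution is $\prod_i(1+t^{\theta_i})/\varpi=-1$.

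So $E_v:=\Theta$ is exceptional. It generates $\mathcal T_v$ by Lemma 3(b), and (1) holds by construction.

### Step 5. Multiples of a primitive class

Let $n\ge2$, $E=E_{v_0}$ and $O=\operatorname{End}(E^{\boxtimes n})=\mathbb C[\mathfrak h_n\otimes\mathbb C^3]$. By (2), $E^{*n}\in\mathcal T_v$.

*The bimodule.* Compute $\operatorname{End}(E^{*n})$ by Lemma 2. Applying (2) to each $kv_0$ forces every $p_j$ to be $0$ or $v_0$, and $m=0$. So only permutations of the blocks contribute, with $N$ constant. Thus $\operatorname{End}(E^{*n})$ is filtered by the twisted bimodules $O_\sigma$, $\sigma\in S_n$, each generated in degree zero. There are no connecting maps, because all degrees are even.

The graphs of distinct permutations meet in codimension at least three in each graph. So there is no $\operatorname{Ext}^1$ between these bimodules, and
$$\operatorname{End}(E^{*n})=\bigoplus_\sigma O\,\tau_\sigma,\qquad \tau_\sigma f=\sigma(f)\tau_\sigma,\qquad \tau_\sigma\tau_{\sigma'}\in\mathbb C\,\tau_{\sigma\sigma'}.$$

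*The crossing is invertible.* Take $n=2$ and write $\tau=\tau_{(12)}$. The function $f=\operatorname{tr}X_1^2$ acts as a nonzero multiple of $c_1^2$. Let $\mathfrak l^\circ\subset\mathfrak l$ be the open set where $f\ne0$ and the two blocks have disjoint spectra. By Lemma 4, over $f\neq0$ the object $E\boxtimes E$ is supported where $X_1\in\mathfrak l^\circ$.

For such $X_1$, the unipotent radical acts simply transitively on $X_1+\mathfrak u$. Hence
$$(E*E)[f^{-1}]=\epsilon_*\big((E\boxtimes E)\otimes\mathcal S\big),\qquad\epsilon:(\mathfrak l^\circ\times\mathfrak g^2)/L\to\mathfrak g^3/G.$$
Here $\mathcal S=\mathcal O_{\mathfrak u^2}\otimes\det\mathfrak u^{-1}$ is a factorization of the nondegenerate quadratic form $\operatorname{tr}X_1[X_2,X_3]$ on $(\mathfrak u\oplus\bar{\mathfrak u})^2$.

The two ends of its Koszul factorization identify $\mathcal S$, up to shift, with $\mathcal O_{\bar{\mathfrak u}^2}\otimes\det\bar{\mathfrak u}^{-1}$. So exchanging the two blocks, which does not change $\epsilon$, gives an invertible endomorphism of $(E*E)[f^{-1}]$. It anticommutes with $c_1$, so it lies in $O[f^{-1}]\tau$. Therefore $\tau^2\ne0$, and we normalize $\tau^2=1$.

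For general $n$, put $\tau_i=1*\dots*\tau*\dots*1$. Distant $\tau_i$ commute, and $\tau_i\tau_{i+1}\tau_i=\kappa\,\tau_{i+1}\tau_i\tau_{i+1}$ for a scalar $\kappa$ determined at $n=3$. Squaring gives $\kappa=\pm1$. The elements $\kappa^i\tau_i$ satisfy the Coxeter relations, so $\operatorname{End}(E^{*n})\cong O\rtimes S_n$.

*Generation.* By induction and Lemma 3(a), an object $F\in\mathcal T_v$ is cuspidal exactly when $\operatorname{Hom}(E^{*n},F)=0$. By Lemmas 3(b) and 4, $\mathcal T_v$ is the orthogonal direct sum of $\operatorname{thick}(E^{*n})$ and its cuspidal subcategory.

Let $E^\lambda$ be the indecomposable summands of $E^{*n}$, indexed by the partitions of $n$. Their Euler matrix is multiplication by the class function $\prod_i\det(1-q_i\sigma\mid\mathfrak h_n)^{-1}$, so it is invertible.

Suppose there is a nonzero cuspidal object. By Step 1 and (4), some $\Theta$ has a nonzero cuspidal summand $\Theta'$. By Step 3, $\chi(\Theta',\Theta')$ is a positive integer. Then $[\Theta']$ and the $[E^\lambda]$ are linearly independent, which contradicts (K). So $E^{*n}$ generates $\mathcal T_v$.

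*The sign.* Suppose $\kappa=-1$, and let $E'$ be the image of $(1+\tau)/2$ on $E*E$. Then $E'*E$ and $E*E'$ correspond to the representations of $S_3$ induced from the two different characters of $S_2$. Their classes differ, which contradicts the commutativity in (K). So $\kappa=1$, and the $S_n$-actions are compatible with Hall products. This completes the induction. ∎

## 4. Independence of the slope

Let $v$ be primitive, with parents $a=v^+$ and $b=v^-$. We construct an equivalence $\mathcal T_{na}\simeq\mathcal T_{nv}$. Iterating reduces to $|v|=1$, where tensoring with a power of the determinant gives $\mathcal T_{nv}\simeq\mathcal T_{(n,0)}$.

Put $E=E_b$ and $F_k=E_{a+kb}$. Theorem A gives triangles
$$E*F_k\to F_k*E\to F_{k+1}.\tag{7}$$
By Lemma 1, $\operatorname{Hom}(F_0*E*E,F_2)=\operatorname{Hom}(F_1*E,F_2)=\mathbb C$. Choose the sign of $\tau\in\operatorname{End}(E*E)$ so that it acts on this line by $-1$. Let $P_n$ be the $S_n$-invariant summand of $E^{*n}$.

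The *position* of a factor in a Hall product is the triple of endomorphisms $\operatorname{tr}(X_i|V_j)/\dim V_j$. The first map in (7) respects positions, by naturality. The second intertwines both positions with that of $F_{k+1}$, because $c$ acts by zero on $\operatorname{Hom}(F_k*E,F_{k+1})=\mathbb C$.

**Lemma 6.** *There is a triangle $Z\to E_a*P_n\to P_{n-1}*E_v$ with $Z\in\operatorname{thick}(E^{*n}*E_a)$. The second map intertwines the positions of $E_a$ and $E_v$.*

*Proof.* Let $B\in\mathcal T_{lb}$, and apply (2) with heights measured from the chord of $b$. We find that $\operatorname{Res}_{jb}$ kills $B*F_k$ and $F_k*B$ for $j>l$. For $j=l$ it sends both naturally to $B\boxtimes F_k$.

Put $G_k=E^{*(n-k)}*F_k$. It follows that $\operatorname{Hom}(G_j,G_k)=0$ for $j<k$. Also $\operatorname{End}(G_k)$ is the regular bimodule over $O'\rtimes S_{n-k}$, where $O'$ is generated by the position $y_0$ of $F_k$ and the positions $y_1,\dots,y_{n-k}$ of the other factors. The identity corresponds to a nonzero central element of degree zero, hence to a scalar. So $\operatorname{End}(G_k)=O'\rtimes S_{n-k}$.

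On $\operatorname{thick}(G_0,\dots,G_n)$, let $\pi_k$ be the semiorthogonal projection to $\operatorname{thick}(G_k)$, and put $H_k=\operatorname{Hom}(G_k,\pi_k(-))$.

Let $Y=F_0*E^{*n}$, with positions $x_0,\dots,x_n$. Iterating (7) filters $Y$ with one copy of $G_{|J|}$ for each subset $J\subset\{1,\dots,n\}$, namely the set of factors absorbed into $F_0$. Since $\operatorname{End}(G_k)$ is even, $\pi_kY$ is a sum of unshifted copies of $G_k$, and $H_k$ turns these triangles into short exact sequences.

Thus $H_k(Y)$ is free over $O'$. Over the fraction field it is a sum of joint eigenlines for the $x_i$. On them $x_0=y_0$, and $(x_1,\dots,x_n)$ runs once through the arrangements of
$$(\underbrace{y_0,\dots,y_0}_{k},y_1,\dots,y_{n-k}).$$
The group $S_n$ permutes these lines transitively.

The surjection $H_k(Y)\to H_k(F_k*E^{*(n-k)})$ is nonzero on a line where $x_1=\dots=x_k=y_0$. If $k\ge2$, then $\tau_1$ preserves that line, and acts on it by $-1$ by our choice of sign. So there are no $S_n$-invariants, and $\pi_k(F_0*P_n)=0$ for $k\ge2$.

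For $k=1$ the invariants have rank one. So $\pi_1(F_0*P_n)=E^\lambda*F_1$ for a one-dimensional representation $\lambda$ of $S_{n-1}$. A nonzero invariant vector has a nonzero component in every eigenline. It therefore has nonzero image in
$$H_1(F_1*P_{n-1})\cong\operatorname{Hom}(G_1,P_{n-1}*F_1).$$
This is a nonzero degree zero map of $\operatorname{End}(G_1)$-modules, so $\lambda$ is trivial. Take $Z=\pi_0(F_0*P_n)$. The last assertion is the equality $x_0=y_0$. ∎

Applying Lemma 6 $n$ times gives a morphism
$$\phi:E_a^{*n}*P_n\to E_v^{*n}$$
that intertwines the positions of corresponding factors $E_a$ and $E_v$. Its cone is built from Hall products with an initial factor of class $(m-1)a+mb$. This class has height $-1$ relative to $v$. By Lemma 1, composition with $\phi$ is an isomorphism
$$\operatorname{End}(E_v^{*n})\xrightarrow{\sim}\operatorname{Hom}(E_a^{*n}*P_n,E_v^{*n}).$$

We obtain a graded algebra map $\operatorname{End}(E_a^{*n})\to\operatorname{End}(E_v^{*n})$. Both algebras are $O\rtimes S_n$, and the map is the identity on differences of positions, hence on $O$. Every nonzero two-sided ideal of $O\rtimes S_n$ meets $O$, so the map is injective. It is bijective because the Hilbert series agree.

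So the dg bimodule $R\operatorname{Hom}(E_a^{*n}*P_n,E_v^{*n})$ is free of rank one on each side, up to quasi-isomorphism. The two dg endomorphism algebras are therefore quasi-isomorphic, and $\mathcal T_{na}\simeq\mathcal T_{nv}$. ∎

## 5. Restoring the centre of mass and forgetting the torus

Adjoin any $G$-invariant polynomial variables of degrees $\delta-\theta_i$. Restricting to their origin shows that the pullback of $E_v^{*n}$ still detects the window. By Lemma 3(b) it generates. This restores the centre of mass, which is $\mathbb C^3$ for $\mathbb T$ and $\mathbb S$, and $\mathbb C^2$ for $\mathbb T^{\rm red}$.

The nonequivariant categories are graded by $\Gamma/(\deg X_1,\deg X_2)=\mathbb Z$ or by $\Gamma/(\deg X_1,\deg X_2,\deg X_3)=\mathbb Z/2$. Passing to such a quotient is the same as adjoining units $s_i$ of the corresponding degrees.

Let $\Lambda$ be the endomorphism algebra of the sum of the bundles in the window. It has finite global dimension [ŠV, Theorem 1.6.3]. A nonequivariant object is a factorization by finite projective $\Lambda[s^{\pm1}]$-modules. Choose a finite graded $\Lambda[s]$-lattice stable under the differential, and replace it by a finite projective resolution. By the previous paragraph, the result is generated by $E_v^{*n}$. Now invert the $s_i$.

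So $E_v^{*n}$ generates in every version. This proves the remaining assertions of Theorems A and B. ∎

The conjecture of Pădurariu and Toda uses a specific object $\mathcal E_{d,w}\in\mathbb T(d)_w$ [PT1]. After removing the centre of mass, it is the pushforward of a line bundle from the derived zero locus of the commutator map $\mathfrak n^2\to[\mathfrak n,\mathfrak n]$, modulo the Borel subgroup. For primitive $(d,w)$, Theorem A makes it a sum of shifts of $E_{(d,w)}$. Where $X_1$ is regular, it is a line bundle on an irreducible closed substack. So there is exactly one summand, and our equivalence is the conjectured one.

We record two consequences.

- By the reduction proved in [PT3], Theorem A gives their conjecture for isotropic Mukai vectors on a K3 surface $S$. If $\mathbf v$ is primitive and isotropic, the stability condition is generic, and $\gcd(d,w)=1$, then $\mathbb T_S(d\mathbf v)_w^{\rm red}$ is the derived category of a twisted K3 surface.
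- By Lemma 3(b) and Step 5, the classes $[E_v^\lambda]$ form a $\mathbb K$-basis of the equivariant K-theory of $\mathbb T(nd)_{nw}$, where $v=(d,w)$ is primitive. This gives the integral McKay isomorphism expected in [PT1, §1.7].

## 6. The Heisenberg relation

Fix a primitive $v=(d,w)$. Put $\mu=w/d$ and $E=E_v$, and measure heights from $v$.

### Framed factorizations

Let $\dim V=m$ and
$$R_m=\mathfrak{gl}(V)^3\oplus\operatorname{Hom}(\mathbb C^r,V)\oplus\operatorname{Hom}(V,\mathbb C^r),$$
with potential $W+\operatorname{tr}(jX_3i)$. Give $i$ and $j$ the degrees of $X_1$ and $X_2$.

A point is *stable* if the image of $i$ generates $V$. Stable critical points have $X_3=0$. So Koszul duality [H] identifies $\mathbb Z$-graded factorizations on the stable locus with $D^b(M_m)$. We allow extra affine parameters throughout.

There are two Hall actions.

- In $F*A$, the block $V_A$ is a subspace killed by $j$. The twist is $\det\mathfrak u^{-1}$.
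- In $A*F$, the block $V_A$ is a quotient in which the image of $i$ vanishes. The twist is $\det\mathfrak u^{-1}\otimes(\det V_A)^r$. This product vanishes on the stable locus.

For $F$ on $R_m\times\mathbb C^2$, let $F*E$ and $E*F$ be the inductions of $F\otimes E\otimes\mathbb C[z]$. Here $\mathbb C^2\times\operatorname{Spec}\mathbb C[z]$ is the centre of mass of the new block, and $z$ has cohomological degree two. Quotients of stable representations are stable. So $F\mapsto F*E$ induces a functor on the stable loci, and this is $\mathsf P$.

Let $\operatorname{Res}^R_p$ and $\operatorname{Res}^L_p$ be the right adjoints of the two actions, where $p$ is the class of the unframed block. Let $\mathcal W$ be the window
$$e\mu-e(m-e)\le\langle\lambda_e,\nu\rangle\le e\mu+e(m-e)+re\qquad(1\le e\le m),$$
and let $\mathcal G\subset\mathcal W$ be defined by strict lower bounds. As in Lemma 1, an object lies in $\mathcal W$ exactly when $\operatorname{Res}^L_p$ vanishes for $h(p)<0$ and $\operatorname{Res}^R_p$ vanishes for $h(p)>0$. It lies in $\mathcal G$ when, in addition, $\operatorname{Res}^L_p$ vanishes for $h(p)=0$.

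We use two window theorems.

- Restriction is an equivalence $\mathcal G\simeq D^b(M_m)$ [HLS].
- Restriction preserves $\operatorname{Hom}(F,F')$ for $F\in\mathcal W$ and $F'\in\mathcal G$ [HL]. Indeed, the normal determinant of the $e$-th unstable stratum has weight $2e(m-e)+re$, so the local cohomology of $F^\vee\otimes F'$ has positive weights.

The category $\mathcal G$ is generated by $\Gamma$-graded objects, so the statements below may be checked on those.

### The framed Mackey filtration

The proof of Lemma 2 applies to framed spaces. If the induction and restriction are on opposite sides, their framing conditions are transverse. If they are on the same side, let $V'$ be the common part of the two unframed blocks. There is then an extra exterior algebra of Tor sheaves, on $r\dim V'$ generators. Its top term cancels the framing twist and shift of $V'$.

The other Tor terms and the extra framing functions raise the weight for $\operatorname{Res}^L$, and lower it for $\operatorname{Res}^R$. So (2) holds, with the sign of the term $(0,m)$ reversed for $\operatorname{Res}^R$. The only new shift occurs when a block of length $e$ passes from one side of the framing to the other. It is $[-re]$, from the $re$ normal framing directions.

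It follows that for $F\in\mathcal G$, both $F*E$ and $E*F$ lie in $\mathcal W$. Their only nonzero $\operatorname{Res}^L_p$ with $h(p)=0$ is at $p=v$. It is $E\otimes F\otimes\mathbb C[z]$, shifted by $[-rd]$ in the case of $F*E$. As in Step 2, the cone of the counit
$$E*F[-rd]\to F*E\tag{8}$$
lies in $\mathcal G$. It represents $\mathsf PF$.

### The adjoint

For $F'\in\mathcal G$ on $R_{m+d}$, put $\varrho F'=R\operatorname{Hom}(E,\operatorname{Res}^R_vF')$, with Hom taken over $\mathfrak{sl}_d^3/GL_d$. This is a factorization on $R_m\times\mathbb C^2\times\operatorname{Spec}\mathbb C[z]$. It is coherent by Lemma 4, and it lies in $\mathcal G$ by transitivity of restriction.

The algebra $\operatorname{End}(F')$ is an Ext algebra on a smooth variety, so it is bounded. Hence every $\operatorname{tr}X_3^k$ acts nilpotently on $F'$, and $F'$ is supported where $X_3$ is nilpotent. So $z$ acts nilpotently on $\varrho F'$, and $\varrho F'$ stays coherent after pushing forward along $z$.

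The second window theorem now gives
$$\operatorname{Hom}(\mathsf PF,F')=\operatorname{Hom}(F*E,F')=\operatorname{Hom}(F,\varrho F').$$
So $\mathsf Q$ exists, and it is $\varrho$ restricted to the stable locus.

### Proof of Theorem C

Apply $\varrho$ to (8) and restrict to the stable locus. Each term has two Mackey pieces, according to whether the removed block comes from $E$ or from $F$.

For $E*F$, the piece $E*\varrho F$ is unstable, and the other piece is $F\otimes\mathbb C[z][-rd]$. For $F*E$, the closed orbit gives $F\otimes\mathbb C[z]$, and the other piece is $\varrho F*E$.

Let $\mathsf N(F)$ be the restriction of $\varrho(F*E)$. All the constructions are natural at the dg level, so we have $\mathbb C[z]$-linear triangles of dg functors
$$\mathrm{id}\otimes\mathbb C[z]\to\mathsf N\to\mathsf{PQ},\qquad \mathrm{id}\otimes\mathbb C[z][-2rd]\xrightarrow{\ \beta\ }\mathsf N\to\mathsf{QP}.$$

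The element $z$ acts nilpotently on the values of both third terms. Hence $\mathsf N[z^{-1}]=\mathrm{id}\otimes\mathbb C[z^{\pm1}]$, and $\beta$ becomes a unit of degree $2rd$ in $HH^*(M_m\times\mathbb C^2)[z^{\pm1}]$. Hochschild cohomology of a smooth variety vanishes in negative degrees. So
$$\beta=\beta_0z^{rd}+\beta_1z^{rd-1}+\cdots,\qquad\beta_k\in HH^{2k},$$
and $\beta_0$ is invertible.

Let $\psi$ be the composite $\mathsf N\to\mathrm{id}\otimes\mathbb C[z^{\pm1}]\to\mathrm{id}\otimes z^{rd}\mathbb C[z]$, where the second map discards lower powers of $z$. Then $\psi\beta$ is triangular with diagonal entries $\beta_0$, so it is an isomorphism. Therefore $\mathsf{QP}$ is isomorphic to the fibre of $\psi$.

On $\mathrm{id}\otimes\mathbb C[z]$, the map $\psi$ is a split surjection with kernel $\bigoplus_{k=0}^{rd-1}\mathrm{id}[-2k]$. The octahedral axiom now gives the triangle of Theorem C. ∎
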